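# Euclidean invariance of the scaling limits of the Ising model in three and higher dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every subsequential scaling limit of the spin field of the nearest-neighbour Ising model on $\mathbb Z^d$ is invariant in law under all rotations. This includes the critical model on $\mathbb Z^3$, where rotational invariance was known only for the two-point function. No assumption is made on critical exponents or on uniqueness of the limit. For every $d\ge5$ we deduce that the critical two-point function is asymptotic to a multiple of $|x|^{2-d}$ and that the spin field converges to the Gaussian free field.

## 1. Introduction

### 1.1 The problem and previous results

The Ising model on $\mathbb Z^d$ has only the symmetries of the lattice, but its critical scaling limit is predicted to be invariant under all rotations. This is part of Polyakov's prediction of conformal invariance [Po]; see the survey [DC]. Write $G(x)=\langle\sigma_0\sigma_x\rangle$. The best previous results known to us are as follows.

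- For $d=2$, Chelkak, Hongler and Izyurov [CHI] proved conformal invariance of all spin correlations, by planar methods.
- For $d=3$, Qiu [Q] recently proved that every subsequential scaling limit of the *two-point function* is rotation invariant. As stated in [Q], that method is restricted to two-point functions. The three-dimensional limit is expected to be non-Gaussian, so its covariance should not determine it.
- For $d\ge4$, scaling limits are Gaussian [A, F, ADC]. For $d\ge5$, $G(x)\asymp|x|^{2-d}$ at criticality [FSS, DP]. The asymptotic formula $G(x)\sim a|x|^{2-d}$ was known only with a small parameter, in very high dimensions or for sufficiently spread-out interactions [Sa, LS1, LS2].

### 1.2 Results

Call a probability measure $\langle\cdot\rangle$ on $\mathbb R^{\mathbb Z^d}$ with finite moments *admissible* if it has the following properties.

**(P1)** It is invariant under translations, signed permutations of the coordinates, and $\sigma\mapsto-\sigma$.

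**(P2)** Let $v=e_1$ or $v=e_1+e_2$, and let $\Theta_v$ be the reflection in $v^\perp$. Then $\langle\overline{\Theta_vF}\,F\rangle\ge0$ for every polynomial $F$ in the spins $\sigma_x$ with $x\cdot v>0$.

**(P3)** For all $n\ge 2$ and all sites $x_1,\dots,x_n$,
$$0\le\langle\sigma_{x_1}\sigma_{x_2}\rangle\Big\langle\prod_{i\ge3}\sigma_{x_i}\Big\rangle\le\Big\langle\prod_i\sigma_{x_i}\Big\rangle\le\sum_{j=2}^n\langle\sigma_{x_1}\sigma_{x_j}\rangle\Big\langle\prod_{i\ne1,j}\sigma_{x_i}\Big\rangle .$$

**(P4)** $G(x+e_1)\le G(x)$ if $x\cdot e_1\ge0$, and $G(x+e_1-e_2)\le G(x)$ if $x\cdot e_1\ge x\cdot e_2$.

The infinite-volume free state of the nearest-neighbour Ising model is admissible at every $\beta$. Indeed, (P2) is reflection positivity [FILS], (P3) consists of Griffiths' inequalities and Newman's Gaussian inequality [N], and (P4) is due to Messager and Miracle-Solé [MMS]. The nearest-neighbour $\varphi^4$ model at $\beta\le\beta_c$ is also admissible [SG, ADC].

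**Theorem 1.** *Let $d\ge2$. Let $\langle\cdot\rangle_k$ be admissible measures, $L_k\to\infty$ and $c_k>0$. Suppose that*
$$\Phi_k(f)=c_k\sum_{x\in\mathbb Z^d}f(x/L_k)\,\sigma_x$$
*converges in law under $\langle\cdot\rangle_k$ for every real $f\in C_c^\infty(\mathbb R^d)$, and call the limiting field $\Phi$. Then, for every isometry $g$ of $\mathbb R^d$, the fields $(\Phi(f\circ g))_f$ and $(\Phi(f))_f$ have the same law.*

The measures may depend on $k$, so near-critical limits are included. For the critical model the theorem gives the following statement, whose main case is $d=3$. Put $\chi_L=\sum_{|x|_\infty\le L}G(x)$.

**Corollary 2.** *Consider the critical Ising model on $\mathbb Z^d$, $d\ge 3$, and let $\Phi_L$ be the field at scale $L$ with $c_L=(L^d\chi_L)^{-1/2}$.*

*(a) Every sequence of scales tending to infinity has a subsequence along which $\Phi_L$ converges, with all its moments. Every limit is Euclidean invariant.*

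*(b) Let $x_1,\dots,x_n\in\mathbb R^d$ and $g\in O(d)$. Suppose that no two of the $x_i$ agree in any coordinate, and likewise for the $gx_i$. Then, as $L\to\infty$,*
$$\Big\langle\prod_i\sigma_{\lfloor Lgx_i\rfloor}\Big\rangle-\Big\langle\prod_i\sigma_{\lfloor Lx_i\rfloor}\Big\rangle=o\big((\chi_L/L^d)^{n/2}\big).$$

*(c) There is a set $J\subset\mathbb N$ of positive lower density such that, along $L=2^j$ with $j\in J$, the ratio of the two correlations in (b) tends to $1$ for every even $n$. No limit along these scales is zero or white noise.*

**Theorem 3.** *For the critical nearest-neighbour Ising model in any dimension $d\ge5$, there is $a_*\in(0,\infty)$ such that*
$$G(x)\sim a_*|x|^{2-d}\qquad(|x|\to\infty).$$
*Moreover, $L^{-(d+2)/2}\sum_xf(x/L)\sigma_x$ converges as $L\to\infty$, in finite-dimensional distributions, to the Gaussian free field with covariance $a_*|x-y|^{2-d}$.*

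We do not prove uniqueness or scale invariance of the limit for $d=3,4$.

### 1.3 Method

Our argument has a point of resemblance to the Gaussian deconvolution of Liu and Slade [LS1, LS2]. Lattice symmetry allows no anisotropy below order four. Hence the remainder left after removing the isotropic part need not be computed. Crude norm bounds, converted into decay of Fourier coefficients, are enough to dispose of it. Liu and Slade obtain these bounds from the lace expansion, which needs a small parameter. We obtain them from reflection positivity and take Fourier coefficients in the angle of rotation.

For two points, the angular argument is due to Qiu [Q]: the correlation is an entire $\pi/2$-periodic function of the angle, of exponential type at most $2<4$, so it is constant. For $n$ points the available type grows with $n$, and this argument alone fails. We proceed in three steps.

1. Diagonal reflection positivity forces the relativistic spectrum condition on the whole Hilbert space (Lemma 6).
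2. A truncation argument continues the $n$-point function analytically, with exponential type at most $\frac32n+1$ in the angle (Proposition 9). It is therefore a trigonometric polynomial, whose degree $D_n$ is a multiple of $4$.
3. The sequence $p\mapsto D_{2p}$ is convex (Lemma 11). Its increments are multiples of $4$, while its asymptotic slope is at most $3$. So it vanishes.

## 2. A rigidity theorem in the plane

Identify $\mathbb R^2$ with $\mathbb C$ and write $z\cdot v$ for the real inner product. Fix a finite set of labels. A *configuration* is a sequence $X=(z_1,\dots,z_n)$, $n\ge0$, of distinct points, each carrying a label. Labels travel with their points and are omitted from the notation. The symbol $\int dX$ includes summation over $n$ and over labels.

For a unit vector $v$, let $\Theta_v$ be the reflection in $v^\perp$. Let $\mathcal E_v$ be the space of complex, continuous, compactly supported functions on the space of configurations contained in $\{z\cdot v>0\}$.

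**Theorem 4.** *Let $S$ be a real measurable function of configurations, with $S(\emptyset)=1$. Assume the following, where (S1) and (S3) are understood almost everywhere.*

**(S1)** *$S$ is invariant under permutations of the labelled points, translations, and the symmetries of the square.*

**(S2)** *For $v=1$ and $v=e^{i\pi/4}$, the form*
$$\langle F,F'\rangle_v=\iint\overline{F(X)}F'(Y)\,S(\Theta_vX,Y)\,dX\,dY$$
*is positive semidefinite on $\mathcal E_v$.*

**(S3)** *There are $B\in(0,\infty)$ and $0\le\Delta<3/2$ such that $|S(X)|\le(B\sqrt n\,\varepsilon^{-\Delta})^n$ whenever $0<\varepsilon\le1$ and the $n$ points of $X$ are at mutual distances at least $\varepsilon$.*

*Then, for every $\theta\in\mathbb R$, $S(e^{i\theta}X)=S(X)$ for almost every $X$.*

The proof occupies this section. We write $\mathbb C_+=\{\operatorname{Re}z>0\}$ and $\Theta z=-\bar z$.

### 2.1 The Hilbert space

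We recall the construction of Osterwalder and Schrader [OS]. Let $\mathcal H$ be the completion of $\mathcal E_1$ modulo null vectors, and let $\Omega$ be the indicator of the empty configuration. For $\operatorname{Re}z\ge0$ put $T(z)F(X)=F(X-z)$. By (S1),
$$\langle F,T(z)F'\rangle=\langle T(\bar z)F,F'\rangle .$$
By (S3), $\sup_{t\ge0}\|T(t)F\|<\infty$. Iterating Cauchy–Schwarz gives
$$\|T(t)F\|\le\|F\|^{1-2^{-k}}\|T(2^kt)F\|^{2^{-k}},$$
so $T(t)$ is a contraction. Strong continuity also follows from (S3). Thus
$$T(t+iy)=e^{-tH+iyP},$$
where $H\ge0$ and $P$ are commuting self-adjoint operators that annihilate $\Omega$.

By (S1), positivity also holds for $v=e^{-i\pi/4}$. For $v_\pm=e^{\pm i\pi/4}$ the same construction gives Hilbert spaces $\mathcal H_\pm$. On them, translation by $tv_\pm$ is $e^{-tH_\pm}$ with $H_\pm\ge0$, and translations along the mirror are unitary.

### 2.2 The spectrum condition

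We need a form of the Malgrange–Zerner flat tube theorem.

**Lemma 5.** *Let $Q$ be continuous on $(0,\infty)^2$. Suppose that, whenever one variable is fixed, $Q$ extends holomorphically to $\mathbb C_+$ in the other, with modulus at most $K$. Then $Q$ extends holomorphically to $\{|\arg u_+|+|\arg u_-|<\pi/2\}$. The extension is bounded by $C_\delta K$ where $|\arg u_+|+|\arg u_-|\le\pi/2-\delta$.*

*Proof.* Let $q(a,b)=Q(e^a,e^b)e^{-a^2-b^2}$. Shifting the contour in either variable gives
$$|\hat q(k,l)|\le CKe^{-\frac\pi2\max(|k|,|l|)} .$$
Fourier inversion extends $q$ to $|\operatorname{Im}a|+|\operatorname{Im}b|<\pi/2$. This gives the extension of $Q$, and the bound when $|u_+|=|u_-|=1$. For other moduli, apply this bound to $Q(r_+\,\cdot\,,r_-\,\cdot\,)$ with $r_\pm>0$. ∎

**Lemma 6.** *The joint spectrum of $(H,P)$ lies in $\{(E,p):|p|\le E\}$.*

*Proof.* Fix $F\in\mathcal E_1$, with joint spectral measure $\mu$. Choose $r$ so that all points of all configurations in its support have modulus less than $r$. For $u_\pm>0$, put $z=3r+u_+v_++u_-v_-$ and
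$$Q(u_+,u_-)=\langle F,T(z)F\rangle=\iint\overline{F(X)}F(Y)\,S(\Theta X,Y+z)\,dX\,dY .$$
The line $\{w:w\cdot v_+=r\}$ separates $\Theta X$ from $Y+3r+u_-v_-$. Translating this line to the origin gives
$$Q(u_+,u_-)=\langle F_1,e^{-u_+H_+}F_2\rangle_{\mathcal H_+}.$$
Here $F_1$ is fixed, and $F_2$ depends on $u_-$ only through a translation along the mirror. Hence $Q(\cdot,u_-)$ extends to $\mathbb C_+$, with a bound independent of $u_-$. The same holds with the variables exchanged, so Lemma 5 applies.

For $t>0$ and real $y$ with $|y|<t$,
$$\int e^{-(3r+t)E+iyp}\,d\mu=Q\Big(\frac{t+y}{\sqrt2},\frac{t-y}{\sqrt2}\Big).$$
The right side is holomorphic in the complex disc $|y|<t$, because there
$$|\arg(t+y)|+|\arg(t-y)|=\Big|\arg\frac{t+y}{t-y}\Big|<\frac\pi2 .$$
If the Fourier transform of a finite positive measure extends holomorphically to a disc about $0$, then the defining integral converges in that disc and represents the extension. We may therefore take $y=-i\alpha t$ with $\alpha\in(-1,1)$. The arguments of $t\pm y$ do not depend on $t$, so Lemma 5 gives
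$$\sup_{t>0}\int e^{-3rE}e^{t(\alpha p-E)}\,d\mu<\infty .$$
Thus $\mu(\alpha p>E)=0$ for every $\alpha\in(-1,1)$. Since the vectors $F$ are dense, the lemma follows. ∎

Consequently
$$T(z,w)=\exp\big(-\tfrac z2(H-P)-\tfrac w2(H+P)\big)\tag{1}$$
is a holomorphic family of contractions on $\mathbb C_+^2$, and $T(z,\bar z)=T(z)$.

### 2.3 Pointwise correlations

Let $U$ be the open set of configurations whose points have distinct real parts. Call $X$ *ordered* if $\operatorname{Re}z_1<\dots<\operatorname{Re}z_n$. Its *gaps* are $\xi_j=z_j-z_{j-1}\in\mathbb C_+$ for $2\le j\le n$. If $X\subset\mathbb C_+$, we also put $\xi_1=z_1$.

**Lemma 7.** *$S$ has a continuous version on $U\cup iU$. For $X\in U$ contained in $\mathbb C_+$ there are vectors $\Psi(X)\in\mathcal H$, with dense linear span $\mathcal D$, such that*
$$\langle\Psi(X),\Psi(Y)\rangle=S(\Theta X,Y),\qquad T(z)\Psi(X)=\Psi(X+z).\tag{2}$$

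*Proof.* Let $F_{X,\delta}$ be the product of radial mollifiers of radius $\delta$ centred at the points of $X$, and put $S_\delta(X)=\int F_{X,\delta}\,S$. Let $0<\eta\le1$ and $\delta<\eta/2$, and consider ordered configurations whose gaps have real part at least $3\eta$. Cutting at the $j$th gap gives
$$S_\delta(X)=\langle F,T(\xi_j-2\eta)F'\rangle .$$
Here $F,F'$ are mollified configurations centred at distance at least $\eta$ from the mirror, and they depend only on the other gaps. By (S3), their norms are bounded in terms of $n$ and $\eta$.

By Lemma 6, $T$ is Lipschitz in operator norm on $\{\operatorname{Re}z\ge\eta\}$. So $S_\delta$ is Lipschitz in each gap, uniformly in $\delta$ and in the other gaps. The Arzelà–Ascoli theorem gives a continuous version of $S$ on $U$, and (S1) gives one on $iU$. They agree on the open set $U\cap iU$. For this version, (S1) and (S3) hold everywhere on $U\cup iU$.

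If $X,Y\in U$ lie in $\mathbb C_+$, then $(\Theta X,Y)\in U$. Therefore $\langle F_{X,\delta},F_{Y,\delta'}\rangle\to S(\Theta X,Y)$ as $\delta,\delta'\to0$. Hence $\Psi(X)=\lim_\delta F_{X,\delta}$ exists and satisfies (2). Finally, $U$ has full measure, and expanding the squared norm of the difference shows that $F=\int F(X)\Psi(X)\,dX$ in $\mathcal H$ for $F\in\mathcal E_1$. So $\mathcal D$ is dense. ∎

### 2.4 Analytic continuation with a linear exponent

We will repeatedly use the following uniqueness principle. If $V\subset\mathbb C$ is a half-plane $\{\operatorname{Re}z>c\}$, then a holomorphic function of $(\xi,\omega)\in V^n\times V^n$ is determined by its values on $\{\omega=\bar\xi\}$. Indeed, this is the set where the coordinates $(\xi+\omega)/2$ and $(\xi-\omega)/2i$ are real. The next lemma is a quantitative version.

**Lemma 8.** *Let $f:\mathbb C_+^n\times\mathbb C_+^n\to\mathcal H$ be holomorphic and let $N\ge0$. Suppose that $\|f\|\le1$ and that $\|f(a,\bar a)\|\le e^{-N}$ for all $a$. Then*
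$$\|f(a,b)\|\le e^{-Nh(a,b)},\qquad h(a,b)=\min_j\frac{\sqrt{\operatorname{Re}a_j\operatorname{Re}b_j}}{|a_j+b_j|}\le\frac12 .$$

*Proof.* The pseudo-hyperbolic distance between $a_j$ and $\bar b_j$ in $\mathbb C_+$ is $\rho_j=|a_j-\bar b_j|/|a_j+b_j|$, and
$$1-\rho_j^2=\frac{4\operatorname{Re}a_j\operatorname{Re}b_j}{|a_j+b_j|^2}.$$
Define $r_j\in[0,1)$ by $2r_j/(1+r_j^2)=\rho_j$. The points $\pm ir_j$ are then at pseudo-hyperbolic distance $\rho_j$ in the unit disc. So there is a conformal map $m_j$ from the disc onto $\mathbb C_+$ with $m_j(ir_j)=a_j$ and $m_j(-ir_j)=\bar b_j$.

Let $r=\max r_j$ and $\rho=\max\rho_j$. If $r=0$ there is nothing to prove. Otherwise put
$$\alpha_j(\zeta)=m_j(\zeta r_j/r),\qquad \tilde f(\zeta)=f\big(\alpha(\zeta),\overline{\alpha(\bar\zeta)}\big).$$
The function $\tilde f$ is holomorphic in the disc, and $\tilde f(ir)=f(a,b)$. The subharmonic function $\log\|\tilde f\|$ is at most $0$ everywhere and at most $-N$ on $(-1,1)$. In the upper half-disc, the harmonic measure of $(-1,1)$ seen from $ir$ is
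$$\frac4\pi\arctan\frac{1-r}{1+r}\ \ge\ \frac{1-r}{1+r}=\sqrt{\frac{1-\rho}{1+\rho}}\ \ge\ \frac{\sqrt{1-\rho^2}}2=h(a,b).$$
The two-constants theorem finishes the proof. ∎

Put $\kappa=\Delta+\frac12$, so that $\kappa<2$.

**Proposition 9.** *Fix $n\ge1$ and the labels. There is a holomorphic map $\Psi_n:\mathbb C_+^n\times\mathbb C_+^n\to\mathcal H$ such that $\Psi_n(\xi,\bar\xi)=\Psi(X)$ for every ordered $X\subset\mathbb C_+$ with gaps $\xi$. It satisfies*
$$\|\Psi_n(e^s\xi,e^{-s}\omega)\|\le Ce^{(\kappa n+1)|s|}\qquad(s\in\mathbb R),\tag{3}$$
*with $C$ locally uniform in $(\xi,\omega)$.*

*Proof.* **Step 1: field operators.** Fix $0<\varepsilon\le1$. For each label, define an operator on $\mathcal D$ by
$$A\Psi(Y)=\Psi(\varepsilon,\,Y+2\varepsilon),$$
where the new point $\varepsilon$ carries that label. Translation invariance gives
$$S(\Theta Y',\varepsilon,Y+2\varepsilon)=S(\Theta Y'-2\varepsilon,-\varepsilon,Y).$$
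By (2) and the density of $\mathcal D$, this shows that $A$ is well defined and symmetric. It maps $\mathcal D$ into itself. Since $S$ is real, $F\mapsto\bar F$ is a conjugation of $\mathcal H$ that commutes with $A$. By von Neumann's theorem, $A$ has a self-adjoint extension. We fix one and still call it $A$.

Let $A_j$ be the operator for the $j$th label of $X$, and suppose that $\operatorname{Re}\xi_j>2\varepsilon$ for all $j$. Put $T_1=T(\xi_1-\varepsilon)$ and $T_j=T(\xi_j-2\varepsilon)$ for $j\ge2$. Then
$$\Psi(X)=T_1A_1T_2A_2\cdots T_nA_n\Omega .\tag{4}$$
The vector on which $A_j$ acts in (4) is
$$\psi_j=\Psi(z_{j+1}-z_j-\varepsilon,\dots,z_n-z_j-\varepsilon),\qquad\psi_n=\Omega .$$
For $m\ge1$ we have $A_j^m\psi_j=\Psi(Y)$, where $Y$ has $N=m+n-j$ points and the points of $(\Theta Y,Y)$ are at mutual distances at least $2\varepsilon$. So (2) and (S3) give
$$\|A_j^m\psi_j\|\le\big(B\sqrt{2N}\,\varepsilon^{-\Delta}\big)^N=\Lambda_N^Ne^{-N},\qquad\Lambda_N:=eB\sqrt{2N}\,\varepsilon^{-\Delta}.\tag{5}$$

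**Step 2: truncation.** For $N\ge n$, let $A_j^{(N)}=A_j\mathbf 1_{[-\Lambda_N,\Lambda_N]}(A_j)$. On the domain $\mathcal O_\varepsilon=\{\operatorname{Re}\xi_j,\operatorname{Re}\omega_j>2\varepsilon\text{ for all }j\}$, define
$$\Psi^{(N)}(\xi,\omega)=T(\xi_1-\varepsilon,\omega_1-\varepsilon)\,A_1^{(N)}\,T(\xi_2-2\varepsilon,\omega_2-2\varepsilon)\,A_2^{(N)}\cdots A_n^{(N)}\Omega .$$
By (1), this function is holomorphic and $\|\Psi^{(N)}\|\le\Lambda_N^n$.

The spectral theorem and (5), with $m=N-n+j\ge1$, give
$$\|(A_j-A_j^{(N)})\psi_j\|\le\Lambda_N^{1-m}\|A_j^m\psi_j\|\le\Lambda_N^{n-j+1}e^{-N}.$$
Now telescope (4), keeping the truncated operators on the left:
$$\Psi(X)-\Psi^{(N)}(\xi,\bar\xi)=\sum_{j=1}^nT_1A_1^{(N)}\cdots T_{j-1}A_{j-1}^{(N)}\,T_j\,(A_j-A_j^{(N)})\psi_j .$$
It follows that
$$\|\Psi(X)-\Psi^{(N)}(\xi,\bar\xi)\|\le n\Lambda_N^ne^{-N}.\tag{6}$$

**Step 3: interpolation.** By (6), Lemma 8 applies to $(\Psi^{(N+1)}-\Psi^{(N)})/(2n\Lambda_{N+1}^n)$ in the variables $a_j=\xi_j-2\varepsilon$ and $b_j=\omega_j-2\varepsilon$. With $h=h(a,b)$, it gives
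$$\|\Psi^{(N+1)}(\xi,\omega)-\Psi^{(N)}(\xi,\omega)\|\le2n\Lambda_{N+1}^ne^{-Nh}.$$
Hence $\Psi^{(N)}$ converges locally uniformly on $\mathcal O_\varepsilon$ to a holomorphic function $\Psi_n$, and
$$\|\Psi_n(\xi,\omega)\|\le C_n\varepsilon^{-n\Delta}\sum_{N\ge0}(N+1)^{n/2}e^{-Nh}\le C_n'\,\varepsilon^{-n\Delta}h^{-n/2-1}.\tag{7}$$
The constants do not depend on $\varepsilon$. By (6), $\Psi_n(\xi,\bar\xi)=\Psi(X)$. By the uniqueness principle, the functions obtained from different $\varepsilon$ agree on their common domains. They therefore define $\Psi_n$ on all of $\mathbb C_+^{2n}$.

Finally, let $(\xi,\omega)$ range over a compact set on which all real parts are at least $c\in(0,1]$. Apply (7) at $(e^s\xi,e^{-s}\omega)$ with $\varepsilon=ce^{-|s|}/4$. Then
$$\operatorname{Re}a_j\ge ce^s/2,\qquad\operatorname{Re}b_j\ge ce^{-s}/2,\qquad|a_j+b_j|\le Ce^{|s|}.$$
So $h\ge c'e^{-|s|}$, and (3) follows. ∎

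### 2.5 Only finitely many harmonics occur

Put $W_n=\langle\Omega,\Psi_n\rangle$. By translation invariance and the uniqueness principle, $W_n$ does not depend on $(\xi_1,\omega_1)$. We regard it as a function of the remaining variables. Then $W_n(\xi,\bar\xi)=S(X)$ for every ordered $X$ with gaps $\xi$, and $W_n$ satisfies the bound (3).

Call $X$ *generic* if no two of its nonzero differences $z_i-z_j$ are orthogonal. Generic configurations are dense and have full measure. If $X$ is generic, no rotation of $X$ has both a vertical and a horizontal difference, so every rotation of $X$ lies in $U\cup iU$. Thus
$$f_X(\theta)=S(e^{i\theta}X)$$
is defined for all real $\theta$, and it has period $\pi/2$.

**Lemma 10.** *There are functions $w_m$, depending on $n$ and the labels, such that for all $(\xi,\omega)$ and all real $s$,*
$$W_n(e^s\xi,e^{-s}\omega)=\sum_{m\in4\mathbb Z,\ |m|\le\kappa n+1}w_m(\xi,\omega)\,e^{ms}.\tag{8}$$

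*Proof.* Let $X$ be generic and $\theta_0\in\mathbb R$. One of $e^{i\theta_0}X$ and $e^{i(\theta_0-\pi/2)}X$ lies in $U$. Order it, and let $\xi$ be its gaps. For small real $\alpha$,
$$f_X(\theta_0+\alpha)=W_n(e^{i\alpha}\xi,e^{-i\alpha}\bar\xi).\tag{9}$$
For some $\delta>0$, the right side is holomorphic in the whole vertical strip $|\operatorname{Re}\alpha|<\delta$. By (3), it is $O(e^{(\kappa n+1)|\operatorname{Im}\alpha|})$ there.

These extensions agree where their strips overlap, since they agree on a real interval. Finitely many strips cover a period. So $f_X$ is entire, $\pi/2$-periodic, and $O(e^{(\kappa n+1)|\operatorname{Im}\theta|})$. Shifting the contour in its Fourier coefficients shows that $f_X$ is a linear combination of the $e^{im\theta}$ with $m\in4\mathbb Z$ and $|m|\le\kappa n+1$.

Let $\mathcal L=\sum_j(\xi_j\partial_{\xi_j}-\omega_j\partial_{\omega_j})$. In (9), $d/d\alpha$ acts as $i\mathcal L$. Hence the holomorphic function
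$$\prod_{m\in4\mathbb Z,\ |m|\le\kappa n+1}(\mathcal L-m)\;W_n$$
vanishes at $(\xi,\bar\xi)$ whenever $\xi$ is the gap sequence of a generic ordered configuration. By continuity and the uniqueness principle, it vanishes identically. Along $s\mapsto(e^s\xi,e^{-s}\omega)$ the operator $\mathcal L$ acts as $d/ds$. Solving the resulting differential equation gives (8). ∎

Let $D_n$ be the largest $|m|$ such that $w_m\not\equiv0$ for some choice of labels. Put $D_n=0$ if there is no such $m$, or if $n=0$. Then
$$D_n\in\{0,4,8,\dots\},\qquad D_n\le\kappa n+1.\tag{10}$$
By (8), $D_n$ is also the least $D\ge0$ such that $W_n(e^s\xi,e^{-s}\omega)=O(e^{D|s|})$ for each fixed $(\xi,\omega)$ and each choice of labels.

### 2.6 Convexity of the degree

**Lemma 11.** *For all $p,q\ge0$, we have $D_{p+q}\le\frac12(D_{2p}+D_{2q})$.*

*Proof.* Suppose first that $p,q\ge1$. For $\xi\in\mathbb C_+^p$ and $\xi'\in\mathbb C_+^q$, put
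$$\xi\star\xi'=(\bar\xi_p,\dots,\bar\xi_2,\ \bar\xi_1+\xi_1',\ \xi_2',\dots,\xi_q').$$
If ordered configurations $X,Y\subset\mathbb C_+$ have gaps $\xi,\xi'$, then $\xi\star\xi'$ is the gap sequence of $(\Theta X,Y)$ after ordering. We claim that, with the corresponding labels,
$$\langle\Psi_p(\xi,\omega),\Psi_q(\xi',\omega')\rangle=W_{p+q}(\xi\star\xi',\,\omega\star\omega').\tag{11}$$
For $\omega=\bar\xi$ and $\omega'=\bar\xi'$ this is (2). Both sides are holomorphic in $(\bar\xi,\bar\omega,\xi',\omega')$, so the uniqueness principle proves (11).

For real $s$ we have $(e^s\xi)\star(e^s\xi')=e^s(\xi\star\xi')$. Taking the two vectors in (11) equal therefore gives
$$\|\Psi_p(e^s\xi,e^{-s}\omega)\|^2=O(e^{D_{2p}|s|}).\tag{12}$$
Every point in the domain of $W_{p+q}$ has the form $(\xi\star\xi',\omega\star\omega')$, as one sees by halving the middle entries. By (11), (12) and Cauchy–Schwarz, $W_{p+q}$ is $O(e^{(D_{2p}+D_{2q})|s|/2})$ along the orbit of that point. This is the claim.

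If $p=0$, use $W_q=\langle\Omega,\Psi_q\rangle$ and (12). The case $q=0$ is the same. ∎

*Proof of Theorem 4.* Lemma 11 for the pair $(p-1,p+1)$ gives
$$2D_{2p}\le D_{2p-2}+D_{2p+2}\qquad(p\ge1).$$
So the increments $D_{2p}-D_{2p-2}$ are nondecreasing in $p$. They are multiples of $4$, and the first is $D_2\ge0$. If the $p$th increment were nonzero, then (10) would give
$$4(q-p+1)\le D_{2q}\le2\kappa q+1\qquad\text{for all }q\ge p .$$
This is impossible, because $2\kappa<4$.

Thus $D_{2p}=0$ for all $p$, and Lemma 11 gives $D_n\le D_{2n}/2=0$ for all $n$. By (8), $\mathcal LW_n=0$. By (9), $f_X$ is constant for every generic $X$. ∎

## 3. Proof of Theorem 1

### Step 1: moment measures

Define positive measures on $(\mathbb R^d)^n$ by
$$M_n^k=c_k^n\sum_{x_1,\dots,x_n}\langle\sigma_{x_1}\cdots\sigma_{x_n}\rangle_k\,\delta_{(x_1,\dots,x_n)/L_k}.$$
They vanish for odd $n$. Iterating (P3) bounds $M_n^k$ by the sum, over pairings of $\{1,\dots,n\}$, of the corresponding products of $M_2^k$.

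In particular, $\langle\Phi_k(f)^4\rangle_k\le3\langle\Phi_k(f)^2\rangle_k^2$ for $f\ge0$. By the Paley–Zygmund inequality, $\Phi_k(f)^2$ is at least half its mean with probability at least $1/12$. Convergence in law therefore forces the variances to be bounded.

Hence, for each $n$, the measures $M_n^k$ are locally bounded uniformly in $k$. All moments converge, and $M_n^k$ converges vaguely to the $n$th moment measure $M_n$ of $\Phi$. For a pairing $\pi$, write $M_\pi=\prod_{\{i,j\}\in\pi}M_2(dx_i,dx_j)$. Passing to the limit in (P3) gives
$$M_n\le\sum_\pi M_\pi,\qquad\quad0\le M_n-M_2\otimes M_{n-2}\le\sum_{\pi\not\ni\{1,2\}}M_\pi .\tag{13}$$

The first bound shows that $\Phi(f)$ has sub-Gaussian moments. So the $M_n$ determine the law of $\Phi$. By (P1), they are invariant under signed permutations and, since $L_k\to\infty$, under all translations.

Write $x=(z,y)\in\mathbb C\times\mathbb R^{d-2}$. The rotations $(z,y)\mapsto(e^{i\theta}z,y)$ and the signed permutations generate $O(d)$. It remains to prove that each $M_n$ is invariant under these planar rotations.

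### Step 2: a two-point bound

Let $\|x\|_{(j)}$ be the sum of the $j$ largest absolute values of the coordinates of $x$. Each $\|\cdot\|_{(j)}$ is a norm. Properties (P1) and (P4) imply
$$G(x)\le G(x')\quad\text{if }\|x'\|_{(j)}\le\|x\|_{(j)}\text{ for all }j.\tag{14}$$
To see this, take the coordinates nonnegative and nonincreasing. Repeatedly lower the last nonzero coordinate of $x$ until the coordinate sums agree. This can only increase $G$. The resulting vector majorises $x'$. By Muirhead's lemma it is obtained from $x'$ by moving units from one coordinate to another that is at least as large, and such moves can only decrease $G$.

Fix $R\ge1$ and write $L=L_k$. For $u\in\mathbb Z^2$ put
$$\Gamma(u)=\sum_{w\in\mathbb Z^{d-2},\ |w|_\infty\le2RL}G_k(u,w).$$
Local boundedness of $M_2^k$ gives $c_k^2L^d\sum_{|u|_1\le L}\Gamma(u)\le C_R$. By (14), $\Gamma(u)\le\Gamma(u')$ whenever $|u'|_1\le|u|_\infty$. At least $r^2$ points of $\mathbb Z^2$ satisfy $|u'|_1\le r$. Hence
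$$c_k^2L^d\,\Gamma(u)\le C_R\min(|u|_\infty,L)^{-2}.$$

Let $0<\varepsilon\le1$, and let $z,z'\in L^{-1}\mathbb Z^2$ satisfy $|z-z'|>\varepsilon$. The $M_2^k$-mass of the pairs $((z,y),(z',y'))$ with $|y|_\infty,|y'|_\infty<R$ is at most
$$c_k^2(2RL+1)^{d-2}\,\Gamma(L(z'-z))\le C_R'\,\varepsilon^{-2}L^{-4}.$$
Now restrict $M_2$ to $|y|_\infty,|y'|_\infty<R$ and project it to the variables $(z,z')$. Letting $k\to\infty$ shows that
$$\text{on }\{|z-z'|>\varepsilon\}\text{ the projection has a density bounded by }C_R'\varepsilon^{-2}.\tag{15}$$

### Step 3: distinct planar positions

Choose finitely many real continuous functions $\phi_\ell$, compactly supported in $(-R,R)^{d-2}$, with $|\phi_\ell|\le1$. The indices $\ell$ will be the labels. For $d=2$, use the single constant $1$.

Project the signed measure $\prod_i\phi_{\ell_i}(y_i)\,M_n(dx_1,\dots,dx_n)$ to $(z_1,\dots,z_n)$, and restrict it to the set where the $z_i$ are distinct. By (13) and (15), it has a density $S$. This density vanishes for odd $n$. For even $n$ and $\varepsilon$-separated configurations, almost everywhere,
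$$|S|\le(n-1)!!\,(C_R'\varepsilon^{-2})^{n/2}\le\big(\sqrt{C_R'n}\;\varepsilon^{-1}\big)^n .$$
Thus (S3) holds with $\Delta=1$, in every dimension.

Property (S1) is inherited from $M_n$. To obtain (S2) for $F\in\mathcal E_v$, apply (P2) to the polynomial
$$\sum_n\sum_{\ell_1,\dots,\ell_n}c_k^n\sum_{(u_i,w_i)\in\mathbb Z^2\times\mathbb Z^{d-2}}F_{\ell_1,\dots,\ell_n}\Big(\frac{u_1}{L_k},\dots,\frac{u_n}{L_k}\Big)\prod_i\phi_{\ell_i}\Big(\frac{w_i}{L_k}\Big)\sigma_{(u_i,w_i)}$$
and let $k\to\infty$. Here we use that both reflections fix the transverse coordinates.

By Theorem 4, $S$ is rotation invariant. Since $R$ and the $\phi_\ell$ are arbitrary, the restriction of $M_n$ to $\{z_i\text{ all distinct}\}$ is invariant under planar rotations.

### Step 4: coinciding planar positions

The measure $M_n$ may charge the sets $Z_{ij}=\{z_i=z_j\}$, for example if $\Phi$ has a white-noise component. Each $Z_{ij}$ is invariant under planar rotations. So it suffices to show that the restriction of $M_n$ to each $Z_{ij}$ is invariant, and by symmetry we need only treat $Z_{12}$. We use induction on even $n$.

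By translation invariance, $M_2$ has the form $dx\,\nu(dx')$ in the variables $x=x_1$ and $x'=x_2-x_1$, for some Radon measure $\nu$. Restricting $M_2$ to $Z_{12}$ restricts $\nu$ to $\{0\}\times\mathbb R^{d-2}$, which planar rotations fix pointwise. This settles $n=2$.

Let $n>2$, and let $\pi$ be a pairing that does not contain $\{1,2\}$. Then $x_1$ and $x_2$ belong to different factors of $M_\pi$. For fixed $x_2$, the set $\{x_1:z_1=z_2\}$ is Lebesgue null. By the form of $M_2$ and Fubini's theorem, $M_\pi(Z_{12})=0$. The second bound in (13) now gives
$$M_n|_{Z_{12}}=(M_2|_{Z_{12}})\otimes M_{n-2},$$
which is invariant by the induction hypothesis. Together with Step 3, this proves Theorem 1. ∎

## 4. Proof of Corollary 2

**(a)** By (14), $G(x)\le G(x')$ whenever $|x'|_1\le|x|_\infty$. Averaging over $x'$ gives
$$G(x)\le C\chi_L\min(|x|_\infty,L)^{-d}\qquad(x\ne0).\tag{16}$$
Hence $\chi_{RL}\le CR^d\chi_L$ for $R\ge1$, and the second moment measures of $\Phi_L$ are locally bounded uniformly in $L$. By (P3), so are the higher ones.

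Along a subsequence, all moment measures converge vaguely. The limiting moments are sub-Gaussian, so $\Phi_L$ converges by the method of moments. Theorem 1 then applies.

**(b)** Put
$$S_L(x_1,\dots,x_n)=(L^d/\chi_L)^{n/2}\Big\langle\prod_i\sigma_{\lfloor Lx_i\rfloor}\Big\rangle .$$
By (P3) and (16), these functions are bounded on compact sets of distinct points, uniformly for large $L$.

The Ising model is reflection positive in coordinate planes through sites and in those through midpoints of bonds [FILS]. So unit translation in a coordinate direction acts on the lattice Osterwalder–Schrader space as a self-adjoint operator $\mathcal T$ with $0\le\mathcal T\le1$. In particular, $\|\mathcal T^{m+1}-\mathcal T^m\|\le1/m$.

Let $V_n$ be the open set of configurations in which no two points agree in any coordinate. On a compact subset of $V_n$, order the points by one coordinate and cut at one gap, as in Lemma 7. This writes $S_L=\langle F,\mathcal T^mF'\rangle$ with $m\ge cL$. The norms of $F$ and $F'$ are bounded, since their squares are rescaled correlations at separated points. So changing that gap by one lattice step changes $S_L$ by $O(1/L)$.

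It follows that, locally on $V_n$,
$$|S_L(X)-S_L(X')|\le C(|X-X'|+1/L).$$
Along any subsequence as in (a), $S_L$ therefore converges locally uniformly on $V_n$ to a continuous density of $M_n$. Since $M_n$ is $g$-invariant, this density takes the same value at $X$ and $gX$ when both lie in $V_n$. Every sequence of scales has such a subsequence, which proves (b).

**(c)** Simon's bound $G(x)\ge c|x|^{1-d}$ [Si] gives $\chi_L\ge cL$. We also have $\chi_{2L}\le C\chi_L$. Hence
$$J=\{j:\chi_{2^{j+1}}\ge\tfrac32\chi_{2^j}\}$$
has positive lower density. For $L=2^j$ with $j\in J$, (14) gives
$$\tfrac12\chi_L\le\chi_{2L}-\chi_L\le CL^dG(Le_1).$$
The sequence $G(me_1)=\langle\sigma_0,\mathcal T^m\sigma_0\rangle$ is log-convex, and $G(Le_1/2)\le C\chi_L/L^d$ by (16). So for every integer $R\ge1$,
$$G(RLe_1)\ge G(Le_1)\Big(\frac{G(Le_1)}{G(Le_1/2)}\Big)^{2(R-1)}\ge c_R\,\chi_L/L^d .$$
By (14), the same lower bound holds for $G(x)$ whenever $|x|_1\le RL$. By (P3), for even $n$ the functions $S_L$ are then bounded below by a positive constant on bounded sets. This and (b) give the convergence of the ratio. It also shows that $M_2$ has a positive density off the diagonal, so the limit is neither zero nor white noise. ∎

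## 5. Proof of Theorem 3

As in [LS1, LS2], we identify the multiple $\lambda|k|^{-2}$ of the Gaussian propagator that carries the leading behaviour of $\hat G$. Here monotonicity provides $\lambda$, and Theorem 1 eliminates the remainder.

We use the following known results for $d\ge5$. The constants are uniform in $\beta\in[\beta_c/2,\beta_c)$.

1. $0\le\hat G_\beta(k)\le C|k|^{-2}$ on $[-\pi,\pi]^d$ [FSS].
2. The function $s\mapsto s^2\hat G_\beta(se_1)$ is nondecreasing on $(0,\pi]$, and for $|k|_1\le\pi/2$,
$$\hat G_\beta(|k|_1e_1)-C\le\hat G_\beta(k)\le\hat G_\beta(|k|_\infty e_1).$$
See [ADC, Proposition 5.4 and Corollary 5.5].
3. At $\beta_c$, $c|x|^{2-d}\le G(x)\le C|x|^{2-d}$ for $x\neq0$ [FSS, DP].
4. Every subsequential scaling limit of the critical spin field is Gaussian [A, F].

**The constant $\lambda$.** By Helly's theorem and weak-\* compactness, choose $\beta_j\uparrow\beta_c$ so that $s^2\hat G_{\beta_j}(se_1)$ converges pointwise to a bounded nondecreasing function $u(s)$, and $|k|^2\hat G_{\beta_j}(k)$ converges weak-\* in $L^\infty$. Write the latter limit as $|k|^2\hat G(k)$.

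The free state is left-continuous in $\beta$, so the integrable function $\hat G$ has Fourier coefficients $G(x)$. For almost every small $k$,
$$\frac{u(|k|_1)}{|k|_1^2}-C\le\hat G(k)\le\frac{u(|k|_\infty)}{|k|_\infty^2}.\tag{17}$$
Put $\lambda=u(0+)$.

**Convergence of the field.** Let $\Phi_L(f)=L^{-(d+2)/2}\sum_xf(x/L)\sigma_x$ and $\hat f_L(p)=L^{-d}\sum_xf(x/L)e^{ip\cdot x/L}$. Then
$$\langle\Phi_L(f)^2\rangle=\int_{[-\pi L,\pi L]^d}L^{-2}\hat G(p/L)\,|\hat f_L(p)|^2\,\frac{dp}{(2\pi)^d}.$$
By input 3, $\chi_L\asymp L^2$. So by Corollary 2(a), every sequence of scales has a subsequence along which $\Phi_L$ converges, with its moments, to some $\Phi$. We may also assume that $|p|^2L^{-2}\hat G(p/L)$, extended by zero, converges weak-\* to $|p|^2K(p)$ for some even function $K$.

By input 1 and Parseval's identity, the region $|p|>R$ contributes $O(R^{-2})$ to the integral, uniformly in $L$. Also $\hat f_L\to\hat f$ locally uniformly. Hence
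$$\mathbb E\,\Phi(f)^2=\int K(p)|\hat f(p)|^2\,\frac{dp}{(2\pi)^d},$$
and (17) gives
$$\frac{\lambda}{|p|_1^2}\le K(p)\le\frac{\lambda}{|p|_\infty^2}\qquad\text{for almost every }p .$$

By Theorem 1, $K$ agrees almost everywhere with a radial function. For almost every radius, the last bounds hold in almost every direction. Letting the direction tend to $e_1$ gives $K(p)=\lambda|p|^{-2}$.

So the covariance of $\Phi$ is $a_*|x-y|^{2-d}$, where
$$a_*=\frac{\lambda\,\Gamma(d/2-1)}{4\pi^{d/2}}$$
and $\Gamma$ now denotes Euler's function. This constant does not depend on the subsequence of scales, and it is positive by input 3. By input 4, $\Phi_L$ converges to the stated Gaussian free field.

**Pointwise asymptotics.** Convergence of the covariance implies that, vaguely,
$$L^{-2}\sum_xG(x)\,\delta_{x/L}\longrightarrow a_*|x|^{2-d}\,dx .\tag{18}$$
Let $x_k\in\mathbb Z^d$ with $L_k=|x_k|\to\infty$. Passing to a subsequence, assume that $x_k/L_k\to x$, where $|x|=1$.

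Fix $\delta\in(0,1)$. Since each $\|\cdot\|_{(j)}$ is a norm, (14) provides small balls $B_\pm$, centred at $(1\pm\delta)x$ and avoiding the origin, such that for large $k$
$$G(x')\le G(x_k)\le G(x'')\qquad\text{for all lattice points }x'\in L_kB_+,\ x''\in L_kB_- .$$
Average over $x'$ and $x''$. By (18) and the mean value property of $|x|^{2-d}$,
$$a_*(1+\delta)^{2-d}\le\liminf_kL_k^{d-2}G(x_k)\le\limsup_kL_k^{d-2}G(x_k)\le a_*(1-\delta)^{2-d}.$$
Letting $\delta\downarrow0$ completes the proof. ∎
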